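\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={33pc,605pt},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ve}{\varepsilon}
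\newcommand{\me}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Averaged heat kernels and the Bourgain--Spencer conjecture]{Averaged heat kernel estimates and the Bourgain--Spencer conjecture for random walks with degenerate weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60K37, 35B27, 39A12, 60J35}
\keywords{random walk, heat kernel, averaged Green function, stochastic homogenization}

\begin{abstract}
We consider a continuous-time random walk on $\Z^d$, $d\ge2$, among independent weights with positive and negative moments of all orders. We show that the kernel of the effective conductance operator is of order $|x|^{-3d}$, and that this exponent is optimal. This proves the Bourgain--Spencer conjecture on the lattice with no restriction on the ellipticity contrast. We also bound derivatives of every order of the averaged Green function and of the averaged heat kernel. The proof combines an exact transformation, which makes the contrast small, with a perturbation expansion of finite order.
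\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Andres, Deuschel and Slowik \cite{ADS16} proved that Gaussian-type upper bounds on the heat kernel survive when uniform ellipticity of the weights is replaced by a moment condition. Such bounds describe the size of the kernel. Its smoothness is much less understood, even for uniformly elliptic weights. In a fixed environment the kernel oscillates on the scale of the lattice, so bounds on higher derivatives can only be expected after averaging. Delmotte and Deuschel \cite{DD05} controlled two derivatives of the averaged kernel. Bourgain \cite{Bo18} discovered that far more is true if the weights are a small i.i.d.\ perturbation of a constant, and the Bourgain--Spencer conjecture asserts that smallness is not needed. In this paper we prove the conjecture for independent weights on the lattice, at the endpoint exponent and without assuming uniform ellipticity.

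\subsection{Setting and results}
Let $d\ge2$. We write $|\cdot|$ for the maximum norm of points of $\R^d$ and for the operator norm of matrices, and we set $B(x,r):=\{y\in\Z^d:|y-x|\le r\}$ and $B(r):=B(0,r)$. Let $\nabla_if(x):=f(x+e_i)-f(x)$, let $\nabla^*$ be the adjoint of $\nabla=(\nabla_1,\dots,\nabla_d)$, and let $\nabla^kf$ be the collection of all differences of order $k$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\ell^2(\Z^d)$, with the scalar product linear in its second argument.

Each nearest neighbour edge $\{x,y\}$ carries a random weight $\om(x,y)\in(0,\infty)$. We collect the weights $\om(x,x+e_i)$, $1\le i\le d$, in a diagonal matrix $\om(x)$, so that $\om$ acts on vector fields by multiplication.

\begin{assumption}\label{ass}
The matrices $\om(x)$, $x\in\Z^d$, are independent and identically distributed, and
\[
\E\big[|\om(0)|^p+|\om(0)^{-1}|^p\big]<\infty\qquad\text{for all }p<\infty .
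\]
\end{assumption}

\begin{remark}
This covers uniformly elliptic i.i.d.\ weights of arbitrary contrast, as well as degenerate laws such as the log-normal one. The entries of a single matrix $\om(x)$ may depend on each other.
\end{remark}

Let $p^\om(t,x,y)$ be the heat kernel of the variable speed random walk, whose generator is $-H$ with
\[
(Hf)(x):=(\nabla^*\om\nabla f)(x)=\sum_{y\sim x}\om(x,y)\big(f(x)-f(y)\big).
\]
We are interested in the averages
\[
\bar p(t,x):=\E\big[p^\om(t,0,x)\big],\qquad \bar g_\la(x):=\int_0^\infty\me^{-\la t}\,\bar p(t,x)\,dt .
\]

Let $\cH$ be the space of random functions $u:\Z^d\to\C$ such that $\E u\equiv0$ and $\E[\|u\|^2+\|\om^{1/2}\nabla u\|^2]<\infty$. The \emph{effective conductance} is the self-adjoint operator $K$ on deterministic vector fields $F\in\ell^2(\Z^d,\C^d)$ defined by
\begin{equation}\label{eq:defK}
\langle F,KF\rangle:=\inf_{u\in\cH}\E\big\|\om^{1/2}(F+\nabla u)\big\|^2 .
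\end{equation}
It is the convolution with a matrix-valued kernel $K(x)$. It describes averaged solutions exactly: for $d\ge3$ the averaged Green function $\bar g_0$ is the Green function of $\nabla^*K\nabla$, see \eqref{eq:green}. Our main result is the following.

\begin{theorem}\label{thm:K}
Suppose that Assumption~\ref{ass} holds.
\begin{enumerate}[(i)]
\item For every $k\ge0$ there exists $C<\infty$ such that
\[
|\nabla^kK(x)|\le C\,(1+|x|)^{-3d-k}\qquad\text{for all }x\in\Z^d .
\]
\item There exist $C<\infty$ and a matrix-valued function $\Phi$ on $\R^d\setminus\{0\}$, positively homogeneous of degree $-3d$, such that
\[
|K(x)-\Phi(x)|\le C\,|x|^{-3d-1/4}\qquad\text{for all }x\in\Z^d\setminus\{0\} .
\]
\end{enumerate}
The constants depend only on $d$, $k$ and upper bounds for the moments in Assumption~\ref{ass}.
\end{theorem}

In particular, the Fourier symbol of $K$ is of class $C^{2d-1,\alpha}$ for every $\alpha<1$. This is the regularity predicted by the Bourgain--Spencer conjecture. As explained in \cite{DGL19}, it means that averaged solutions are described by higher-order homogenized equations up to almost the order $2d$, four times the order available for the random solutions.

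For the random walk we obtain the following estimates. In part (i) the limit is the $k$-th difference of the averaged Green function if $d\ge3$.

\begin{theorem}\label{thm:hk}
Suppose that Assumption~\ref{ass} holds and let $k\ge1$. There exist $c,C\in(0,\infty)$ such that for all $x\ne0$ and $t>0$ the following hold.
\begin{enumerate}[(i)]
\item The limit $\nabla^k\bar g(x):=\lim_{\la\downarrow0}\nabla^k\bar g_\la(x)$ exists, and $|\nabla^k\bar g(x)|\le C\,|x|^{2-d-k}$.
\item $|\nabla^k\bar p(t,x)|\le C\,|x|^{2-d-k}\,(t+|x|^2)^{-1}$.
\item If in addition the weights are bounded from above and $\sqrt t\le|x|\le t$, then
\[
|\nabla^k\bar p(t,x)|\le C\,t^{-(d+k)/2}\exp\big(-c\,|x|^2/t\big).
\]
\end{enumerate}
\end{theorem}

The exponent $3d$ in Theorem~\ref{thm:K} cannot be improved. This is already visible in the model studied by Bourgain.

\begin{example}\label{ex}
Let $\om(x)=(1+\delta\sigma(x))I$, where $0<\delta\le1/2$ and the $\sigma(x)$ are i.i.d.\ with values in $[-1,1]$, mean zero and positive variance.
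\end{example}

\begin{lemma}\label{lem:opt}
In Example~\ref{ex} we have $\Phi(e_1)\ne0$ for all sufficiently small $\delta$.
\end{lemma}

The proof is given in Appendix~\ref{app:opt}.

Let us compare these statements with earlier work. For uniformly elliptic stationary weights, derivatives up to order two of the averaged kernels were studied by Conlon and Naddaf \cite{CN00} and by Delmotte and Deuschel \cite{DD05}. Marahrens and Otto \cite{MO15} bounded all moments of the first and the mixed second derivatives of the Green function. For Example~\ref{ex} with $d\ge3$ and small $\delta$, Bourgain \cite{Bo18}, building on an unpublished note of Sigal, proved $|K(x)|\le C|x|^{-2d+\ve}$. Kim and Lemm \cite{KL19} improved this to $|x|^{-3d+\ve}$, where $\delta$ has to be small depending on $\ve$. They deduced Theorem~\ref{thm:hk}\,(i) for $k\le d+1$ and small $\delta$, and they conjectured that $3d$ is the optimal exponent. Duerinckx, Lemm and Pagano \cite{DLP24} extended the perturbative theory to correlated continuum media.

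The non-perturbative conjecture is formulated by Duerinckx, Gloria and Lemm in \cite{DGL19}. The strongest result towards it that we know of is due to Duerinckx \cite{Du23}, who obtained half of the conjectured order for a class of uniformly elliptic continuum coefficients. To our knowledge, the bound on $K$ without loss in the exponent, and the bound on $\nabla^k\bar g$ for all $k$, are new even for small $\delta$.

For degenerate weights, the upper bounds of \cite{ADS16} have been extended to general speed measures in \cite{ADS19} and complemented by lower bounds in \cite{AH21}. Quenched and averaged on-diagonal bounds for long-range models appear in \cite{ACSY26}, and quantitative estimates on the corrector in \cite{AN19,GQ26}.

\begin{remark}
The conjecture can also be posed for continuum or dependent coefficients, which we do not treat. The bound in Theorem~\ref{thm:hk}\,(ii) has the Gaussian order $t^{-(d+k)/2}$ when $|x|$ is comparable to $\sqrt t$. We do not claim that it is optimal when $|x|$ is much smaller.
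\end{remark}

\subsection{The method}
In Example~\ref{ex} the operator $K$ is a power series in $\delta$. Each term is a sum over paths from $x$ to $0$. A path contributes only if it cannot be cut into two independent pieces, and this forces it to travel between the two points three times. Each trip costs a factor $|x|^{-d}$. This mechanism is the one behind \cite{Bo18,KL19}. The difficulty in those papers is to sum the series, and it is there that smallness of $\delta$ enters.

We do not sum a series. Instead we fix a large length $L$ and replace $\om$ by
\[
T=\big(\om^{-1}+L^2\nabla\nabla^*\big)^{-1}.
\]
The optimal flux in \eqref{eq:defK} has deterministic divergence. For this reason the effective conductance of $T$ is exactly $(K^{-1}+L^2\nabla\nabla^*)^{-1}$, and no information is lost. The operator $T$ has two useful properties. By Davies' perturbation method its range is not much larger than $L$. Moreover, on gradient fields it differs from its mean by a negative power of $L$. To see this we show that a single weight has small influence, and we apply a concentration inequality.

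As a result, $n$ terms of the expansion around $\E T$ determine $K$ up to an error $L^{b-cn}$, while each of them is at most $C_nL^b|x|^{-3d+\ve}$. The essential point is that $b$ does not depend on $n$. We can therefore take $n$ large but fixed, and then let $L$ be a small power of $|x|$. Finally, the loss $\ve$ is removed by showing that each term is homogeneous of degree $-3d$ up to an error which is smaller by a power of $|x|$.

Several ingredients come from elsewhere. Davies' method \cite{Da93} and Sobolev inequalities with averaged weights are used in the spirit of \cite{ADS16}. Note also that $-\nabla^*T\nabla$ generates a walk whose weights are built from the heat kernel, much as in \cite[Remark~1.7]{ADS16}. The combination of elliptic regularity with concentration goes back to Naddaf and Spencer \cite{NS98}, see also \cite{GO11}. The reduction of contrast by coarse-graining is the theme of \cite{AK24}, and exponentially localized coarse operators are familiar from numerical homogenization \cite{MP14}.

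Section~\ref{sec:small} carries out the reduction to small contrast, and Section~\ref{sec:terms} estimates the terms of the expansion. The theorems are proved in Section~\ref{sec:proofs}. Appendix~\ref{app:tech} contains the facts about Fourier symbols that we use.

Constants $c,C$ may change from line to line. They may depend on $d$, on the moment bounds and on fixed parameters such as $k,\ve,n,N,\kappa,p$, but never on $L,\la,x,t$. Exponents denoted by $b$ may also change, but they depend \emph{only} on $d$ and on the number of derivatives considered. A quantity is called \emph{negligible} if it is $O(L^{-N})$ for every $N$, uniformly in the environment.

\section{Reduction to small contrast}\label{sec:small}

We identify a convolution operator $A$ with its kernel and write $\hat A(\xi)$, $\xi\in[-\pi,\pi]^d$, for its symbol. The symbol of $\nabla$ is the column vector $q(\xi)=(\me^{i\xi_l}-1)_{l\le d}$. Put $\E^\perp:=1-\E$ and $\Sigma:=\{\la\in\C\setminus\{0\}:|\arg\la|\le3\pi/4\}$. We will often use that
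\begin{equation}\label{eq:sector}
|\alpha+\la\beta|\ge c\,(\alpha+|\la|\beta)\qquad\text{for }\alpha,\beta\ge0,\ |\arg\la|\le7\pi/8 .
\end{equation}

\subsection{A-priori estimates for the effective conductance}
Let $\la\in\Sigma$ and let $F\in\ell^2$ be deterministic. By \eqref{eq:sector} and the Lax--Milgram lemma there is a unique $u_F\in\cH$ such that
\begin{equation}\label{eq:cell}
\E\big[\la\langle w,u_F\rangle+\langle\nabla w,\om(F+\nabla u_F)\rangle\big]=0\qquad\text{for all }w\in\cH .
\end{equation}
Set $K_\la F:=\E[\om(F+\nabla u_F)]$. By stationarity $K_\la$ commutes with translations.

\begin{lemma}\label{lem:apriori}
Let $\la\in\Sigma$.
\begin{enumerate}[(i)]
\item Let $u\in\cH$ and $J=\om(F+\nabla u+G)$ with $\E\|\om^{1/2}G\|^2<\infty$. Suppose that $\E[\la\langle w,u\rangle+\langle\nabla w,J\rangle]=0$ for all $w\in\cH$. Then
\[
\|\E J-K_\la F\|^2\le C\,\E\|\om^{1/2}G\|^2 .
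\]
In particular, $\|K_\la\|\le C$.
\item We have $|\la+q^*\hat K_\la q|\ge c(|\la|+|\xi|^2)$ for a.e.\ $\xi$, and
\[
\E\big[(\la+H)^{-1}\big]=(\la+\nabla^*K_\la\nabla)^{-1}.
\]
\item For every $x$, $K_\la(x)\to K(x)$ as $\la\downarrow0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Subtract \eqref{eq:cell} and take $w=u-u_F$. By \eqref{eq:sector} we get $\E\|\om^{1/2}\nabla w\|^2\le C\,\E\|\om^{1/2}G\|^2$. Since $\E J-K_\la F=\E[\om(\nabla w+G)]$, the claim follows from the Cauchy--Schwarz inequality. The choice $u=0$, $G=-F$ bounds $\|K_\la\|$.

(ii) Taking $w=u_F$ in \eqref{eq:cell} gives
\[
\langle F,K_\la F\rangle=\E\|\om^{1/2}(F+\nabla u_F)\|^2+\la\,\E\|u_F\|^2 .
\]
The first term on the right is at least $c\|F\|^2$, because $F=\E[F+\nabla u_F]$. Hence $|\langle f,(\la+\nabla^*K_\la\nabla)f\rangle|\ge c(|\la|\|f\|^2+\|\nabla f\|^2)$ for all $f\in\ell^2$. Letting $\hat f$ concentrate at a point gives the bound on the symbol.

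Now let $F=\nabla f$. Testing \eqref{eq:cell} with bounded functions supported at one site shows that, almost surely, $(\la+H)(f+u_F)=(\la+\nabla^*K_\la\nabla)f$ pointwise. The function $f+u_F$ lies in $\ell^2$ and has finite energy. By the Borel--Cantelli lemma $\max_{B(r)}|\om|=o(r^2)$, so multiplication with linear cut-off functions approximates $f+u_F$ in the form norm. Thus it lies in the form domain of $H$, and it equals $(\la+H)^{-1}(\la+\nabla^*K_\la\nabla)f$. Take expectations.

(iii) For $\la>0$ the number $\langle F,K_\la F\rangle$ is the minimum over $\cH$ of $\E[\|\om^{1/2}(F+\nabla u)\|^2+\la\|u\|^2]$. It decreases to \eqref{eq:defK}, and we conclude by polarization.
\end{proof}

\subsection{Localization by Davies' method}
Fix $\kappa\in(0,1/2]$, to be chosen in Section~\ref{sec:proofs}. For a large integer $L$ put
\[
\La:=L^\kappa,\qquad R:=L^2 .
\]
An environment $a$ is \emph{admissible} if all its weights lie in $[\La^{-1},\La]$. Let $\om'$ be obtained from $\om$ by replacing each weight with the closest point of this interval. For admissible $a$ and $m\in\Sigma$ we set $H^a:=\nabla^*a\nabla$ and
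\begin{equation}\label{eq:T}
T^a_m:=\big(a^{-1}+m^{-1}\nabla\nabla^*\big)^{-1}=a-a\nabla(m+H^a)^{-1}\nabla^*a .
\end{equation}

\begin{lemma}\label{lem:davies}
If $a$ is admissible, $m\in\Sigma$ and $|m|\ge L^{-2}/10$, then
\[
\big|m(m+H^a)^{-1}(x,y)\big|+(\La L)^{-2}\,|T^a_m(x,y)|\le C\exp\Big(-\frac{c\,|x-y|}{\sqrt\La\,L}\Big).
\]
\end{lemma}

\begin{proof}
Let $\psi$ be bounded and real with $|\nabla\psi|\le\eta/(\sqrt\La L)$, where $\eta\le1$. Expanding the product on each edge gives
\[
\big|\langle\me^\psi u,H^a\me^{-\psi}u\rangle-\langle u,H^au\rangle\big|\le C\eta\,\big(\langle u,H^au\rangle+L^{-2}\|u\|^2\big).
\]
For small $\eta$ this and \eqref{eq:sector} imply $\|\me^\psi(m+H^a)^{-1}\me^{-\psi}\|\le C/|m|$. Choose $\psi$ proportional to $|\cdot-y|\wedge|x-y|$. The bound on $T^a_m$ then follows from \eqref{eq:T}.
\end{proof}

In the rest of this section $m=L^{-2}$. We abbreviate $T^a:=T^a_m$, $T:=T^{\om'}$ and $\bar T:=\E T$. For admissible $a_1,a_2$ we have
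\begin{equation}\label{eq:resolvent}
T^{a_1}-T^{a_2}=T^{a_1}\big(a_2^{-1}-a_1^{-1}\big)T^{a_2}.
\end{equation}
By Lemma~\ref{lem:davies}, changing the environment outside $B(x,R)$ therefore has a negligible effect on $T^a(x,y)$. Define
\[
D:=T-\bar T,\qquad D'(x,y):=\one_{\{|x-y|\le R\}}\,\E\big[D(x,y)\,\big|\,\om(x'),\,x'\in B(x,R)\big].
\]
For a random kernel $A$ let $\|A\|_*:=\sum_h\sup_{x,\om}|A(x,x+h)|$. This dominates the operator norm. We have shown that
\begin{equation}\label{eq:star}
\|T\|_*+\|\bar T\|_*+\|D'\|_*\le CL^b,\qquad\|D-D'\|_*\text{ is negligible}.
\end{equation}

\subsection{Concentration}
The operator $D$ is not small, but it is small on gradients and on slowly varying fields. To express this, let $M$ be the operator of averaging over $B(\cdot,L)$. For vector fields $F_0,F_1$ and functions $w,v$ put
\[
U(F_0,F_1,w):=L^{-1}F_0+MF_1+L\nabla w,\qquad Vv:=\big(0,\ \nabla Mv,\ L^{-1}(1-M^2)v\big).
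\]
Then $UV=\nabla$. Since $UU^*\le2+L^2\nabla\nabla^*\le2\La(T^a)^{-1}$ and $T^a\le\La$, we have
\begin{equation}\label{eq:UTU}
\|U^*T^aU\|\le2\La,\qquad\|T^aU\|^2\le2\La^2 .
\end{equation}

The next lemma bounds the influence of a single weight. It is proved by Widman's hole-filling argument \cite{Wi71}. We write $\|f\|_{p,A}:=(|A|^{-1}\sum_A|f|^p)^{1/p}$, and $\one_x$ denotes multiplication with the indicator of $\{x\}$.

\begin{lemma}\label{lem:influence}
For every $A_0<\infty$ there exists $\ga=\ga(d,A_0)\in(0,1/4]$ with the following property. If $a$ is admissible and $\|a\|_{d,B(x,r)}+\|a^{-1}\|_{d,B(x,r)}\le A_0$ for all integers $r\in[L^{1/(2d)},L]$, then
\[
\|\one_xT^aU\|\le C\La^2L^{-\ga}.
\]
\end{lemma}

\begin{proof}
We may take $x=0$. Let $X$ be the vector field equal to $e_i$ at the origin and to zero elsewhere. Put $h:=(m+H^a)^{-1}\nabla^*aX$ and $J:=T^aX=a(X-\nabla h)$. Then $\nabla^*J=mh$, so we have to estimate
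\[
U^*J=(L^{-1}J,\ MJ,\ L^{-1}h).
\]
Testing the equation for $h$ with $h$ gives $\langle h,(m+H^a)h\rangle\le\La$. Consequently,
\[
\sup|h|^2\le C\big(m\|h\|^2+\|\nabla h\|^2\big)\int\frac{d\xi}{m+|\xi|^2}\le C\La^2\log L .
\]

Let $e(r):=\sum_{y\notin B(r)}(\nabla h\cdot a\nabla h+mh^2)(y)$. Fix an integer $r\in[L^{1/(2d)},L^{1/d}]$, let $A:=B(4r)\setminus B(r)$, and let $h_A$ be the mean of $h$ over $A$. Since $d\ge2$, the Sobolev--Poincar\'e inequality holds on $A$, as one sees by covering $A$ with a chain of overlapping cubes. Together with H\"older's inequality it gives
\begin{align*}
\big\||a|(h-h_A)^2\big\|_{1,A}
&\le\|a\|_{d,A}\,\|h-h_A\|_{\frac{2d}{d-1},A}^2
\le Cr^2\,\|a\|_{d,A}\,\|\nabla h\|^2_{\frac{2d}{d+1},A}\\
&\le Cr^2\,\|a\|_{d,A}\,\|a^{-1}\|_{d,A}\,\|\nabla h\cdot a\nabla h\|_{1,A}.
\end{align*}
Choose $0\le\zeta\le1$ with $\zeta=1$ on $B(2r)$, $\zeta=0$ outside $B(3r)$ and $|\nabla\zeta|\le1/r$. The function $\varphi:=h-\zeta(h-h_A)$ is constant near the origin, so $\sum(\nabla\varphi\cdot a\nabla h+m\varphi h)=0$. The sites outside $B(4r)$ contribute $e(4r)$ to this sum. On $B(r)$ we have $\nabla\varphi=0$, and on $A$ we have $|\nabla_l\varphi|\le|\nabla_lh|+|h-h_A|/r$. Hence
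\[
e(4r)\le C_1\big(e(r)-e(4r)\big)+Cmr^d\sup|h|^2 ,
\]
where $C_1$ depends only on $d$ and $A_0$. The last term is at most $C\La^2L^{-1/2}$. Therefore $e(4r)\le\frac{C_1}{1+C_1}e(r)+C\La^2L^{-1/2}$. We iterate this over the allowed range of $r$ and obtain $e(r_1)\le C\La^2L^{-2\ga}$ for $r_1:=4L^{1/d}$.

It follows that $L^{-2}\|h\|^2\le e(r_1)+Cmr_1^d\sup|h|^2\le C\La^2L^{-2\ga}$. Next, $\|J\|\le\La$, and $M$ maps $\ell^1$ to $\ell^2$ with norm at most $L^{-d/2}$. Splitting $J$ into its parts outside and inside $B(r_1)$ we get
\[
\|MJ\|\le\big(\La\,e(r_1)\big)^{1/2}+C\La\,(r_1/L)^{d/2}\le C\La^2L^{-\ga}.\qedhere
\]
\end{proof}

We use the matrix Efron--Stein inequality of Paulin, Mackey and Tropp \cite[Theorem~4.2]{PMT16}. Let $\mathbf X$ be a bounded, centred, Hermitian random matrix which is a function of finitely many independent variables $\om(x)$. Let $\mathbf X^{(x)}$ be obtained by resampling $\om(x)$, and put $\mathbf V:=\frac12\sum_x\E[(\mathbf X-\mathbf X^{(x)})^2\,|\,\om]$. Then, for every integer $p\ge1$,
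\begin{equation}\label{eq:ES}
\E\tr\mathbf X^{2p}\le C_p\,\E\tr\mathbf V^p ,
\end{equation}
where $C_p$ depends only on $p$.

Let $\chi_y$ and $\chi_y^+$ be the indicators of $B(y,R)$ and $B(y,3R)$, and set
\[
W:=U^*D'U .
\]

\begin{prop}\label{prop:conc}
The kernel $W(x,y)$ vanishes for $|x-y|>2R$ and depends only on the restriction of $\om$ to $B(x,2R)$. We have $\|W\|\le5\La$. Moreover, there exists $\ga>0$, independent of $\kappa$, such that for every $p<\infty$,
\[
\E\big[\|\chi_yW\|^p\big]^{1/p}\le C\La^4L^{-\ga/2}.
\]
\end{prop}

\begin{proof}
The first statements follow from the definitions, \eqref{eq:star} and \eqref{eq:UTU}. For the last one let $y=0$, and let $a$ equal $\om'$ on $B(5R)$ and $I$ elsewhere. Up to a negligible error, $\|\chi_0W\|$ is bounded by the norm of
\[
\mathbf X:=\chi_0^+\,U^*\big(T^a-\E T^a\big)U\chi_0^+ .
\]
This is a Hermitian matrix of dimension at most $CR^d$. Let $a^{(x)}$ be the environment resampled at $x$, and put $\Theta:=\max_{x\in B(5R)}\|\one_xT^{a^{(x)}}U\|$. By \eqref{eq:resolvent},
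\[
(\mathbf X-\mathbf X^{(x)})^2=(\mathbf X-\mathbf X^{(x)})(\mathbf X-\mathbf X^{(x)})^*\le\La^2\Theta^2\;\chi_0^+U^*T^a\one_xT^aU\chi_0^+ .
\]
Summing over $x$ and using \eqref{eq:UTU} gives $\|\mathbf V\|\le\La^4\,\E[\Theta^2\,|\,\om]$.

We have $|a^{\pm1}|\le1+|\om^{\pm1}|$. Choose $A_0$ large in terms of the $d$-th moments of $|\om(0)^{\pm1}|$. By the Marcinkiewicz--Zygmund inequality, the hypothesis of Lemma~\ref{lem:influence} then fails at a given site only with negligible probability. On that event we use \eqref{eq:UTU}. Since $a^{(x)}$ has the law of $a$, we get $\E\Theta^{2p}\le CR^d(\La^2L^{-\ga})^{2p}$. Thus \eqref{eq:ES} yields
\[
\E\|\mathbf X\|^{2p}\le CR^{2d}\,(\La^4L^{-\ga})^{2p}.
\]
This proves the claim for the exponent $2p$ whenever $p\ge4d/\ga$, and hence for all exponents.
\end{proof}

\subsection{The reference propagator}
Let $\rho\ge1$. We call a periodic matrix-valued symbol $\phi$ \emph{regular at scale $\rho$} if for all multi-indices $\alpha$ and all $0<|\xi|\le\pi$,
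\[
|\partial^\alpha\phi(\xi)|\le C_\alpha\,(|\xi|^{-1}+\rho)^{|\alpha|}.
\]
We call it \emph{homogeneous at scale $\rho$} if in addition there is a function $\phi_0$ on $\R^d\setminus\{0\}$, positively homogeneous of degree zero, such that
\[
|\partial^\alpha\phi_0(\xi)|\le C_\alpha|\xi|^{-|\alpha|},\qquad
|\partial^\alpha(\phi-\phi_0)(\xi)|\le C_\alpha\,\rho|\xi|\,(|\xi|^{-1}+\rho)^{|\alpha|}.
\]
Both classes increase with $\rho$ and are closed under sums and products. By Bernstein's inequality they contain the trigonometric polynomials of degree at most $C\rho$ which are bounded by $C$.

For $z=0$ or $|\arg z|\le7\pi/8$ we define, through its symbol,
\[
\Ga_z:=V\big(z+\nabla^*\bar T\nabla\big)^{-1}V^* .
\]

\begin{lemma}\label{lem:Gamma}
Uniformly in $z$, the symbol $\hat\Ga_z$ is regular at scale $L$ with constants $C_\alpha\le C\La^b$, where $b$ depends only on $d$ and $\alpha$. The symbol $\hat\Ga_0$ is homogeneous at scale $L$ with constants of the same form.
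\end{lemma}

\begin{proof}
By \eqref{eq:T}, $\nabla^*T\nabla=m(1-P)$, where $P:=m(m+H^{\om'})^{-1}$ is a symmetric Markov kernel. So the symbol of $\nabla^*\bar T\nabla$ is
\[
\psi(\xi)=L^{-2}\sum_x\E[P(0,x)]\,\big(1-\cos(\xi\cdot x)\big).
\]
By Lemma~\ref{lem:davies}, $\sum_xP(0,x)|x|^l\le C(\La L)^l$ for every $l$. Also $T\ge(\La+L^2\nabla\nabla^*)^{-1}$, which gives $\psi\ge|q|^2/(\La+L^2|q|^2)$.

Consider the functions $L^2\psi(\eta/L)$ and $L\hat V(\eta/L)$ for $|\eta|\le\pi L$. Their derivatives of order $l\ge0$ are bounded by $C\La^l$. For the second function this holds because the kernel of $LV$ has range $2L$ and bounded $\ell^1$-norm. They vanish at $\eta=0$ to second and first order, respectively, and the first is at least $c\La^{-1}(|\eta|\wedge1)^2$. Since $|z+\psi|\ge c\psi$, the Leibniz rule gives the first claim. For the second, let $\phi_0$ be the quotient of the quadratic Taylor terms of $\hat V\hat V^*$ and $\psi$, and use Taylor's formula for $|\eta|\le1$.
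\end{proof}

\section{Decay of the terms of the expansion}\label{sec:terms}

In this section $L\ge1$ is any integer and $R=L^2$. We let $W$ be any stationary random operator on $\ell^2(\Z^d,\C^{d'})$, $d'\le2d+1$, with $\|W\|\le1$ and with the two locality properties stated in Proposition~\ref{prop:conc}. We let $\Ga$ be a deterministic convolution operator whose symbol is regular at scale $L$. For $j\ge1$ we study the convolution operator
\begin{equation}\label{eq:Kj}
\cK_j:=\E\big[W(\Ga\,\E^\perp W)^j\big],
\end{equation}
where each $\E^\perp$ acts on everything to its right. Fix $\ve\in(0,1)$ and put
\[
[A]_k:=\max_{l\le k}\,\sup_x\,(1+|x|)^{3d+l-\ve}\,|\nabla^lA(x)| .
\]

\begin{prop}\label{prop:terms}
\begin{enumerate}[(i)]
\item For every $k\ge0$, $[\cK_j]_k\le CR^{3d+k}$.
\item Suppose that $\hat\Ga$ is homogeneous at scale $L$. Then, for all $\theta\in[1,2]$ and $x,x'\in\Z^d$ with $x\ne0$ and $|x'-\theta x|\le3$,
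\[
\big|\theta^{3d}\cK_j(x')-\cK_j(x)\big|\le CR^{10d}\,|x|^{-3d-1/2}.
\]
\end{enumerate}
Here $C$ depends only on $d,j,k,\ve$ and on the constants $C_\alpha$ of $\hat\Ga$ with $|\alpha|\le2(d+k+1)$.
\end{prop}

Note that the powers of $R$ do not depend on $j$.

\subsection{Irreducible partitions}
Let $A=(A_1,\dots,A_j)$ be bounded convolution operators, and number the factors $W$ in the product $WA_1W\cdots A_jW$ by $0,\dots,j$. For a partition $\pi$ of $\{0,\dots,j\}$, let $\E_\pi(A)$ be the expectation of this product when different blocks of $\pi$ use independent copies of the environment. Define the cumulants $\cC_\pi(A)$ by
\[
\E_\pi(A)=\sum_{\pi'\text{ refines }\pi}\cC_{\pi'}(A).
\]
By M\"obius inversion, $\cC_\pi$ is a linear combination of the $\E_{\pi'}$ with $\pi'$ refining $\pi$. On the level of matrix entries it is computed by taking the product, over the blocks of $\pi$, of the classical joint cumulants of the entries of $W$.

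Call $i\in\{1,\dots,j\}$ a \emph{cut} of $\pi$ if $\{0,\dots,i-1\}$ is a union of blocks. Call $\pi$ \emph{irreducible} if it has no cut. Expanding each $\E^\perp=1-\E$ in \eqref{eq:Kj}, we see that $\cC_\pi$ occurs with the coefficient $\sum_S(-1)^{|S|}$, where $S$ runs over all sets of cuts of $\pi$. Hence
\begin{equation}\label{eq:boolean}
\cK_j=\sum_{\pi\text{ irreducible}}\cC_\pi(\Ga,\dots,\Ga).
\end{equation}
This is the known relation between Boolean and classical cumulants, cf.\ \cite{Le02}. From now on $\pi$ is a fixed irreducible partition.

Let $\tau_hf:=f(\cdot+h)$, and let $\mathcal I$ be a union of blocks with $0\in\mathcal I$ and $j\notin\mathcal I$. By stationarity we may replace $W$ by $\tau_{-h}W\tau_h$ at all indices in $\mathcal I$ without changing $\cC_\pi$. This gives
\begin{equation}\label{eq:shift}
\tau_h\,\cC_\pi(A)=\cC_\pi(\tau_{\epsilon_1h}A_1,\dots,\tau_{\epsilon_jh}A_j),\qquad\epsilon_i:=\one_{\{i-1\in\mathcal I\}}-\one_{\{i\in\mathcal I\}} .
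\end{equation}

We regard the blocks of $\pi$ as the vertices of a multigraph with $j$ \emph{lines}. Line $i$ joins the blocks of $i-1$ and $i$. The blocks of $0$ and $j$ are the \emph{roots}. If they are distinct, a \emph{forest} is a set of lines which becomes a spanning tree when the roots are identified.

\begin{lemma}\label{lem:count}
Group the blocks into clusters in such a way that the roots lie in different clusters, and let $\nu$ be the number of the remaining clusters. Then each root cluster is joined to other clusters by at least three lines, and each remaining cluster by at least two. In particular, at least $\nu+3$ lines join different clusters.
\end{lemma}

\begin{proof}
The lines $1,\dots,j$ form a trail from one root to the other which visits every block. So a root cluster is joined to other clusters by an odd number of lines. If there were only one such line, it would be a cut of $\pi$. Every other cluster is entered and left.
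\end{proof}

For $f\ge0$ on $\Z^d$ let $|f|_p:=(R^{-d}\sum_yf(y)^p)^{1/p}$, with $|f|_\infty:=\sup f$.

\begin{lemma}\label{lem:forest}
Suppose that the roots are distinct and that $\|\chi^+_yA_i\chi^+_{y'}\|\le f_i(y-y')$, where $f_i(y+h)\le Cf_i(y)$ for $|h|\le R$. Let $\mathcal F$ be a forest and $0\le\eta\le1/(2j)$. Then there are exponents $p_i$, with $1/p_i\le1-\eta$ for all $i$ and $1/p_i\le j\eta$ for $i\notin\mathcal F$, such that
\[
\sup_x|\cC_\pi(A)(x)|\le C\prod_{i=1}^j|f_i|_{p_i}.
\]
If $\eta=0$, then $p_i=1$ for $i\in\mathcal F$ and $p_i=\infty$ otherwise.
\end{lemma}

\begin{proof}
Write the $i$-th factor $W$ as $|B(R)|^{-1}\sum_{y_i}\chi_{y_i}W\chi^+_{y_i}$. The summand depends only on $\om$ in $B(y_i,3R)$. A joint cumulant vanishes if its arguments split into two independent groups. So a tuple $(y_0,\dots,y_j)$ contributes to $\cC_\pi(A)(x)$ only if $|y_0-x|\le3R$, $|y_j|\le3R$, and any two points belonging to the same block are within distance $6jR$. Its contribution is at most $CR^{-d(j+1)}\prod_if_i(y_{i-1}-y_i)$.

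We now replace the points of each block by a single position, which is $x$ or $0$ for the roots. This gives $|\cC_\pi(A)(x)|\le C\int\prod_if_i$. Here $f_i$ is evaluated at the difference of the positions of the ends of line $i$, and each non-root position is integrated against $R^{-d}$ times the counting measure.

If line $l$ is deleted, the trail splits into two pieces, each attached to a root. Hence there is a forest $\mathcal F_l$ which does not contain $l$. Give $\mathcal F_1,\dots,\mathcal F_j$ the weights $w_l:=\eta$, and give $\mathcal F_0:=\mathcal F$ the weight $w_0:=1-j\eta$. Put $1/p_i:=\sum_{l:\,i\in\mathcal F_l}w_l$. The lines with $p_i=\infty$ are bounded by their suprema. For the others, H\"older's inequality and integration along each forest, starting from its leaves, give
\[
\int\prod_{i:\,p_i<\infty}f_i\le\prod_{l:\,w_l>0}\Big(\int\prod_{i\in\mathcal F_l}f_i^{p_i}\Big)^{w_l}=\prod_{i:\,p_i<\infty}|f_i|_{p_i}.\qedhere
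\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:terms}}
Fix a smooth function $\zeta$ on $\R^d$ with $\zeta(y)=1$ for $|y|\le1$ and $\zeta(y)=0$ for $|y|\ge2$. For $r\ge R$ put $\Ga^{<r}(y):=\zeta(y/r)\Ga(y)$ and $\Ga^{>r}:=\Ga-\Ga^{<r}$. Then $\|\Ga^{<r}\|\le C$, because the Fourier transform of $\zeta$ is integrable. By Lemma~\ref{lem:fourier}\,(i), $|\nabla^l\Ga(y)|\le C|y|^{-d-l}$ for $|y|\ge R$. In Lemma~\ref{lem:forest} we may therefore use, for $p>1$,
\begin{align}
f(y)&=C(1+|y|/R)^{-d},&|f|_p&\le C&&\text{for }\Ga^{<r},\label{eq:short}\\
f(y)&=Cr^{-l}R^d(r+|y|)^{-d},&|f|_p&\le Cr^{-l}(R/r)^{d(1-1/p)}&&\text{for }\nabla^l\Ga^{>r}.\label{eq:long}
\end{align}

\begin{proof}[Proof of (i)]
Since $\|\cK_j\|\le C$, we may assume that $|x|\ge C_0R$ with $C_0$ large. Let $r:=|x|/(8j)$. On each line we write $\Ga=\Ga^{<r}+\Ga^{>r}$, and we fix one of the resulting $2^j$ terms of $\cC_\pi$. Its lines are called \emph{short} or \emph{long} accordingly. Let the clusters be the connected components formed by the short lines. If the roots lie in the same cluster, the term vanishes on $B(x,k)$, because its kernel is supported in $B(2jr+CR)$.

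Otherwise let $l\le k$, and apply \eqref{eq:shift} with $\mathcal I$ the cluster of $0$. All lines with $\epsilon_i\ne0$ are long. By the discrete Leibniz rule, a difference of order $l$ of our term is thus a sum of at most $j^l$ terms of the same kind, in which the long lines carry $l$ differences in total and are shifted by at most $l$.

Form a forest by choosing a spanning tree of short lines in each cluster and adding $\nu$ long lines. By Lemma~\ref{lem:count} it omits at least three long lines. Lemma~\ref{lem:forest} with small $\eta>0$, together with \eqref{eq:short} and \eqref{eq:long}, now gives the bound
\[
Cr^{-l}(R/r)^{3d-\ve}\le CR^{3d}|x|^{-3d-l+\ve}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (ii)]
We may assume that $|x|\ge C_0R^3$. Put $\rho:=|x|^{1/3}$ and $r:=|x|/(8j)$. This time we write $\Ga=\Ga^{<\rho}+\Ga^{>\rho}$ on each line and fix one of the resulting terms. Its lines are called \emph{inner} or \emph{outer} accordingly, and the clusters are the components formed by the inner lines. As before, we may assume that the roots lie in different clusters. Then there are at least $\nu+3$ outer lines.

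\emph{Case 1: there are at least $\nu+4$ outer lines.} Split each outer line further into the long part $\Ga^{>r}$ and the medium part $\Ga^{>\rho}-\Ga^{>r}$. The latter satisfies \eqref{eq:long} with $l=0$ and with $\rho$ in place of $r$. If the roots are connected by inner and medium lines, the term vanishes at $x$ and $x'$. Otherwise build a forest greedily, using first inner, then medium and then long lines. It contains exactly $\nu$ outer lines, so it omits at least four of them. At least three of these are long, by Lemma~\ref{lem:count} applied to the components formed by the inner and medium lines. By Lemma~\ref{lem:forest} with small $\eta$, the term is bounded by
\[
C\big((R/r)^{3d}(R/\rho)^d\big)^{1-j\eta}\le CR^{4d}|x|^{-3d-1/2}.
\]

\emph{Case 2: there are exactly $\nu+3$ outer lines.} By Lemma~\ref{lem:count}, every outer line joins different clusters, each root cluster meets exactly three of them, and each other cluster meets exactly two. A cluster of the last kind is entered once and left once, so it is an interval of consecutive indices. It is also a union of blocks. Its contribution to $\cC_\pi$ therefore factors out as a deterministic convolution operator with norm at most $C$ and range at most $C\rho$.

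We absorb these operators into the adjacent outer lines. What remains are the two root clusters and three composite lines $A_1,A_2,A_3$. An odd number of these join the two clusters, and by irreducibility this number is not one. So $A_1$ and $A_3$ lead from the cluster of $0$ to that of $j$, and $A_2$ leads back. Each $\hat A_i$ is a product of symbols which are homogeneous at scale $\rho$. By Lemma~\ref{lem:fourier}\,(ii) there are functions $\Psi_i$, homogeneous of degree $-d$ and with bounded $C^1$-norm on the unit sphere, such that
\[
|A_i(y)-\Psi_i(y)|\le C\rho\,|y|^{-d-1}\qquad\text{for }|y|\ge\rho^2 .
\]

Both root clusters have spatial extent at most $C\rho$. The value of our term at $x'$ therefore involves $A_1$ and $A_3$ only on $B(x',C\rho)$, and $A_2$ only on $B(-x',C\rho)$. If the three kernels are bounded there by $\beta_1,\beta_2,\beta_3$, then this value is at most
\[
CR^{3d}(\log|x|)^j\beta_1\beta_2\beta_3 .
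\]
Indeed, this is Lemma~\ref{lem:forest} with $\eta=0$ and a forest of inner lines. For the inner lines we take $f(y)=C(1+|y|/R)^{-d}(1+|y|/\rho)^{-1}$, and for the composite lines we take $f\equiv CR^d\beta_i$.

Hence we may replace the three kernels on these balls by the constant matrices $\Psi_1(\theta x)$, $\Psi_2(-\theta x)$ and $\Psi_3(\theta x)$, at the cost of an error
\[
CR^{3d}(\log|x|)^j\rho\,|x|^{-3d-1}\le CR^{3d}|x|^{-3d-1/2}.
\]
After this replacement the value is a trilinear function of the three matrices. By \eqref{eq:shift} this function does not depend on $x'$. The same argument applies to the value at $x$, with $\theta=1$. By homogeneity of the $\Psi_i$, the two main terms differ exactly by the factor $\theta^{-3d}$.

Summing over all terms and over $\pi$ in \eqref{eq:boolean} completes the proof.
\end{proof}

\section{Bounds on the effective conductance and the heat kernel}\label{sec:proofs}

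\subsection{An expansion of finite order}
We return to the operators of Section~\ref{sec:small}. For $n\ge2$ and $\la\in\Sigma\cup\{0\}$ we define a number $m$ and an approximation $\tilde K_\la$ as follows.

If $|\la|>L^{-2}/10$, let $m:=\la$ and $\tilde K_\la:=\E T^{\om'}_\la$.

If $|\la|\le L^{-2}/10$, let $m:=L^{-2}$ and $z:=\la/(1-\la/m)$. Note that $z=0$ or $|\arg z|\le7\pi/8$. Let $\iota X:=(X,0,0)$, so that $U\iota=L^{-1}$, and put
\begin{equation}\label{eq:tildeK}
\tilde K_\la:=\bar T+L^2\sum_{j=1}^{n-1}(-1)^j\,\iota^*\,\E\big[W(\Ga_z\E^\perp W)^j\big]\,\iota .
\end{equation}

We can apply Proposition~\ref{prop:terms} to $W/(5\La)$ and $\Ga_z/\La^b$. This produces factors $\La^{bn}$. The exponent $\kappa$ will always be chosen \emph{after} $n$, and so small that all the powers of $\La$ which occur below are at most $L^{\ga/4}$. This is possible because $\ga$ does not depend on $\kappa$. With this convention, Proposition~\ref{prop:terms} and Lemma~\ref{lem:davies} give, for any fixed $l$,
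\begin{equation}\label{eq:tildebound}
[\tilde K_\la]_l\le CL^b ,
\end{equation}
where $b$ does not depend on $n$.

\begin{prop}\label{prop:approx}
Let $k\ge2$ and $N\ge1$. One can choose $n$ and $\kappa$ such that, for all large $L$ and all $\la\in\Sigma$, there are kernels $S_{ii'}$ with $[S_{ii'}]_k\le CL^b$ and
\[
\sup_x\Big|K_\la(x)-\tilde K_\la(x)-\sum_{i,i'=1}^d\nabla_i\nabla_{i'}^*S_{ii'}(x)\Big|\le CL^{-N}.
\]
The exponent $b$ does not depend on $N$.
\end{prop}

\begin{proof}
\emph{Step 1: an approximate flux.} Let $X$ be the vector field equal to a unit vector at the origin and to zero elsewhere. Suppose first that $|\la|\le L^{-2}/10$. Define
\[
Z_0:=L\iota X,\qquad Z_{j+1}:=-\Ga_z\E^\perp WZ_j,\qquad Y_j:=UZ_j,\qquad Y:=\sum_{j=0}^nY_j .
\]
Then $Y_0=X$. Since $UV=\nabla$, we have $Y=X+\nabla v$ with
\[
v:=-\big(z+\nabla^*\bar T\nabla\big)^{-1}\nabla^*\E^\perp D'(Y-Y_n).
\]
Put $J:=\bar TY+D'(Y-Y_n)$. Because $\E v=0$ and $\E D'=0$, we find
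\[
\E J=\tilde K_\la X,\qquad zv=-\nabla^*\E^\perp J,\qquad TY-J=(D-D')Y+D'Y_n .
\]
Now set
\begin{equation}\label{eq:uF}
u:=-\la^{-1}\nabla^*\E^\perp J,\qquad F:=X-m^{-1}\nabla\nabla^*\E J .
\end{equation}
Using $T^{-1}=(\om')^{-1}+m^{-1}\nabla\nabla^*$ and $\la^{-1}=z^{-1}+m^{-1}$, we obtain $J=\om(F+\nabla u+G)$ with
\begin{equation}\label{eq:G}
G:=\big(\om^{-1}-(\om')^{-1}\big)J-T^{-1}\big((D-D')Y+D'Y_n\big).
\end{equation}
If $|\la|>L^{-2}/10$, we take $J:=T^{\om'}_\la X$ and define $u$ and $F$ by \eqref{eq:uF}. Then again $\E J=\tilde K_\la X$ and $J=\om(F+\nabla u+G)$, where $G$ is now just the first term in \eqref{eq:G}.

\emph{Step 2: the residual is small.} For a random field $Z$ let $\|Z\|_{(s,p)}$ be the norm $|\cdot|_s$ of the function $y\mapsto\E[\|\chi_yZ\|^p]^{1/p}$. Then $\|Z\|_{(2,2)}^2$ is comparable to $\E\|Z\|^2$, and $\|AZ\|_{(s,p)}\le\|A\|_*\|Z\|_{(s,p)}$. Since $\|\chi_yWZ\|\le\|\chi_yW\|\,\|\chi_y^+Z\|$, Proposition~\ref{prop:conc} gives
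\[
\|\E^\perp WZ\|_{(s,p)}\le C\La^4L^{-\ga/2}\,\|Z\|_{(s,2p)} .
\]
As in \eqref{eq:short} we have $\|\chi_y\Ga_z\chi_{y'}\|\le C\La^b(1+|y-y'|/R)^{-d}$. So Young's inequality gives
\[
\|\Ga_zZ\|_{(s',p)}\le C\La^b\,\|Z\|_{(s,p)}\qquad\text{for }1\le s<s' .
\]
We start from $\|Z_0\|_{(1,p)}\le CL$, which holds for all $p$, and raise $s$ from $1$ to $2$ in $j$ equal steps. This yields
\[
\|Y_j\|_{(2,4)}\le CL^{2-j\ga/4},\qquad0\le j\le n .
\]
Together with \eqref{eq:star} and Lemma~\ref{lem:davies}, this shows that $\|J\|_{(2,4)}\le CL^b$ in both cases of Step~1.

For a stationary field of matrices $\beta(x)$, H\"older's inequality gives
\[
\|\beta Z\|_{(2,2)}\le CR^{d/4}\,\E\big[|\beta(0)|^4\big]^{1/4}\,\|Z\|_{(2,4)} .
\]
We use this with $\beta=\om^{1/2}$ and with $\beta=\om^{1/2}(\om^{-1}-(\om')^{-1})$. In the second case the fourth moment is negligible by Assumption~\ref{ass}. In view of \eqref{eq:star}, \eqref{eq:G} and $\|T^{-1}\|_*\le CL^2$, we conclude that $u\in\cH$ and
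\[
\big(\E\|\om^{1/2}G\|^2\big)^{1/2}\le CL^{b-n\ga/4}.
\]
By \eqref{eq:uF} the function $\la u+\nabla^*J$ is deterministic, so Lemma~\ref{lem:apriori}\,(i) applies. Write $\phi$ for the symbol of $\tilde K_\la$ and put $Q:=I-m^{-1}qq^*\phi$. By Parseval's identity we obtain
\begin{equation}\label{eq:err}
\|\mathcal E\|_{L^2}\le CL^{b-n\ga/4},\qquad\text{where }\mathcal E:=\phi-\hat K_\la Q .
\end{equation}

\emph{Step 3: inversion.} A direct computation gives
\[
\big(I+m^{-1}qq^*\hat K_\la\big)\,Q=I-m^{-1}qq^*\mathcal E .
\]
Since $|m|^{-1}\le10L^2$ and $|\hat K_\la|\le C$, we have $|Q^{-1}|\le CL^2$ at almost every point where $|\mathcal E|\le L^{-3}$. By \eqref{eq:tildebound}, $Q$ is Lipschitz with constant $CL^{b_1}$, where $b_1$ depends only on $d$. If $n$ is large, then by \eqref{eq:err} the set $\{|\mathcal E|>L^{-3}\}$ has smaller measure than a ball of radius $L^{-b_1-3}$. It follows that $|Q^{-1}|\le CL^2$ everywhere.

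Therefore
\[
\hat K_\la=\phi Q^{-1}-\mathcal EQ^{-1}=\phi+m^{-1}\phi\,Q^{-1}qq^*\phi-\mathcal EQ^{-1}.
\]
For large $n$, the Fourier coefficients of the last term are at most $CL^{-N}$. The middle term equals $\sum_{i,i'}q_i\bar q_{i'}\hat S_{ii'}$ with $\hat S_{ii'}:=m^{-1}\phi\,Q^{-1}e_ie_{i'}^*\phi$. Finally, \eqref{eq:tildebound} with $l=2(3d+k)$ and Lemma~\ref{lem:algebra} give $[S_{ii'}]_k\le CL^b$.
\end{proof}

\begin{corro}\label{cor:eps}
For every $\ve\in(0,1)$ and $k\ge0$ there exists $C<\infty$ such that $[K_\la]_k\le C$ for all $\la\in\Sigma$, and $[K]_k\le C$.
\end{corro}

\begin{proof}
Apply Proposition~\ref{prop:approx} and \eqref{eq:tildebound} with $\ve/2$ in place of $\ve$. For $l\le k$ and all large $L$ this gives
\[
|\nabla^lK_\la(x)|\le CL^b(1+|x|)^{-3d-l+\ve/2}+CL^{-N}.
\]
As $b$ does not depend on $N$, we may take $N:=2b(3d+k)/\ve$. For large $|x|$ choose $L:=\lfloor|x|^{\ve/(2b)}\rfloor$. For bounded $|x|$ use $\|K_\la\|\le C$. The bound on $K$ follows from Lemma~\ref{lem:apriori}\,(iii).
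\end{proof}

\subsection{The sharp exponent}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
(ii) Proposition~\ref{prop:approx} with $k=2$ gives
\[
|K_\la(x)-\tilde K_\la(x)|\le CL^b|x|^{-3d-1}+CL^{-N}.
\]
Let $\la\downarrow0$ with $L$ fixed. Then $\Ga_z\to\Ga_0$ strongly, so the same bound holds for $K-\tilde K_0$. By Lemma~\ref{lem:davies} we have $|\bar T(x)|\le CL^b|x|^{-3d-1}$. To the other terms in \eqref{eq:tildeK} we apply Proposition~\ref{prop:terms}\,(ii). For $\theta\in[1,2]$, large $|x|$ and $|x'-\theta x|\le3$ we get
\[
|\theta^{3d}K(x')-K(x)|\le CL^b|x|^{-3d-1/2}+CL^{-N}.
\]
With $N:=4b(3d+1)$ and $L:=\lfloor|x|^{1/(4b)}\rfloor$ this becomes
\begin{equation}\label{eq:defect}
|\theta^{3d}K(x')-K(x)|\le C|x|^{-3d-1/4}.
\end{equation}
For $y\in\R^d\setminus\{0\}$ let $\Phi_t(y):=t^{3d}K(\lfloor ty\rfloor)$. If $|y|=1$ and $t$ is large, then \eqref{eq:defect} gives $|\Phi_{\theta t}(y)-\Phi_t(y)|\le Ct^{-1/4}$ for all $\theta\in[1,2]$. Hence $\Phi(y):=\lim_{t\to\infty}\Phi_t(y)$ exists for every $y\ne0$ and is homogeneous of degree $-3d$. Moreover, $|\Phi-\Phi_t|\le Ct^{-1/4}$ on $\{|y|=1\}$. Taking $t=|x|$ proves (ii).

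(i) For any $f$ on $\Z^d$ and integers $k\ge0$, $h\ge1$ we have
\begin{equation}\label{eq:interp}
|\nabla^kf(x)|\le Ch^{-k}\max_{B(x,kh)}|f|+Ch\max_{B(x,kh)}|\nabla^{k+1}f| .
\end{equation}
Indeed, compare $\nabla_{i_1}\cdots\nabla_{i_k}f(x)$ with its average over the points $x+\sum_ls_le_{i_l}$, $0\le s_l<h$, and note that the average telescopes.

Let $f(x):=2^{3d}K(2x)-K(x)$ and $\ve:=1/(8k+4)$. By \eqref{eq:defect} and Corollary~\ref{cor:eps},
\[
|f(x)|\le C|x|^{-3d-1/4},\qquad|\nabla^{k+1}f(x)|\le C|x|^{-3d-k-1+\ve}.
\]
So \eqref{eq:interp} with $h=\lfloor|x|^{1-2\ve}\rfloor$ gives $|\nabla^kf(x)|\le C|x|^{-3d-k-\ve}$ for large $|x|$.

Let $|x'|$ be large and $x:=\lfloor x'/2\rfloor$. By Corollary~\ref{cor:eps}, the $k$-th differences of $K(2\,\cdot)$ at $x$ differ from $2^k\nabla^kK(x')$ by at most $C|x|^{-3d-k-1+\ve}$. Since $|x'|=2|x|+O(1)$, we conclude that
\[
|x'|^{3d+k}\,|\nabla^kK(x')|\le|x|^{3d+k}\,|\nabla^kK(x)|+C|x|^{-\ve}.
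\]
Iterate this inequality until a bounded set is reached. The errors form a convergent geometric series, and (i) follows.
\end{proof}

\subsection{Heat kernel bounds}

\begin{proof}[Proof of Theorem~\ref{thm:hk}]
For $\la\in\Sigma$ let $\bar g_\la$ be the kernel of $\E[(\la+H)^{-1}]$. By Lemma~\ref{lem:apriori}\,(ii),
\begin{equation}\label{eq:green}
\bar g_\la(x)=\int_{[-\pi,\pi]^d}\frac{\me^{i\xi\cdot x}}{\la+q^*\hat K_\la q}\,\frac{d\xi}{(2\pi)^d}.
\end{equation}
By Corollary~\ref{cor:eps} and Lemma~\ref{lem:apriori}\,(iii), $\hat K_\la\to\hat K$ uniformly as $\la\downarrow0$. By dominated convergence the limit in (i) exists, and for $d\ge3$ formula \eqref{eq:green} extends to $\la=0$ with $K_0=K$.

Corollary~\ref{cor:eps} and Lemma~\ref{lem:algebra}\,(i) imply $|\partial^\alpha\hat K_\la|\le C|\xi|^{-|\alpha|}$ for every $\alpha$. With the lower bound in Lemma~\ref{lem:apriori}\,(ii) we get
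\[
\big|\partial^\alpha(\la+q^*\hat K_\la q)^{-1}\big|\le C\,|\xi|^{-|\alpha|}\,(|\la|+|\xi|^2)^{-1}.
\]
We multiply the symbol by $k$ components of $q$ and apply Lemma~\ref{lem:fourier}\,(i), once with $\beta=k-2$ and once with $\beta=k$. This gives
\[
|\nabla^k\bar g_\la(x)|\le C\,|x|^{-d-k}\big(|x|^2\wedge|\la|^{-1}\big),\qquad\la\in\Sigma ,
\]
which proves (i).

For (ii) we use
\[
\bar p(t,x)=\frac1{2\pi i}\int\me^{\la t}\,\bar g_\la(x)\,d\la ,
\]
where the contour is the boundary of $\Sigma\cap\{|\la|\ge1/t\}$. The integral of $|\me^{\la t}|$ along this contour is at most $C/t$. Hence $|\nabla^k\bar p(t,x)|\le Ct^{-1}|x|^{-d-k}(|x|^2\wedge t)$, as claimed.

For (iii) we may assume that $t$ is large. We first show that
\begin{equation}\label{eq:gauss}
\bar p(t,y)\le Ct^{-d/2}\,\me^{-c_1|y|^2/t}\qquad\text{for }|y|\le2t .
\end{equation}
Let $N_0$ be the first radius from which on the norms $\|\cdot\|_{2d,B(r)}$ of $\sum_{y\sim\cdot}\om(\cdot,y)$ and of $\sum_{y\sim\cdot}\om(\cdot,y)^{-1}$ stay below twice their limits. By \cite[Theorem~1.10]{ADS16}, for $\sqrt t\ge N_0\vee2$,
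\[
p^\om(t,0,y)\le Ct^{-d/2}\big(1+|y|/\sqrt t\big)^{C}\exp\big(-c\,(\mathrm d^2/t\wedge\mathrm d)\big).
\]
Here $\mathrm d$ is the distance from $0$ to $y$ when each edge $e$ has length $1\wedge\om(e)^{-1/2}$. For bounded weights $\mathrm d\ge c|y|$. On the event $\{N_0>\sqrt t\}$ we use instead the a-priori estimate \cite[Lemma~3.1]{ADS16}. For bounded weights it gives $p^\om(t,0,y)\le\exp(-\eta|y|+C\eta^2t)$ for all $\eta\in[0,1]$, and hence $p^\om(t,0,y)\le\me^{-c|y|^2/t}$. By the Marcinkiewicz--Zygmund inequality this event has probability at most $Ct^{-d/2}$. This proves \eqref{eq:gauss}.

Now let $h:=\lceil c_2\sqrt t\,\me^{-c_2|x|^2/t}\rceil$, where $c_2>0$ is so small that $kh\le|x|/2$ and $kc_2\le c_1/8$. If $h\ge2$, we insert \eqref{eq:gauss} and part (ii), with $k+1$ in place of $k$, into \eqref{eq:interp}. This gives (iii). If $h=1$, then $t^{k/2}\le C\me^{kc_2|x|^2/t}$, and (iii) follows from \eqref{eq:gauss} alone.
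\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:opt}}\label{app:opt}

\begin{proof}
Let $\Ga$ be the convolution operator with symbol $qq^*/(q^*q)$. This symbol is homogeneous at scale $1$. The operator $\Ga\E^\perp$ is the orthogonal projection onto the closure of $\nabla\cH$. The optimal field $Y$ in \eqref{eq:defK}, taken in this closure, thus satisfies $Y=-\delta\,\Ga\E^\perp\sigma(F+Y)$. Hence
\[
K=I+\sum_{j\ge1}(-1)^j\delta^{j+1}\cK_j ,
\]
where $\cK_j$ is given by \eqref{eq:Kj} with $W=\sigma$ and $L=1$. Clearly $\|\cK_j\|\le1$.

For $x\ne0$ only partitions with distinct roots contribute to $\cK_j(x)$. By Lemma~\ref{lem:count}, no such partition is irreducible for $j\le2$, and for $j=3$ only $\{\{0,2\},\{1,3\}\}$ is. Therefore $\cK_1(x)=\cK_2(x)=0$ and
\[
\cK_3(x)=\E[\sigma(0)^2]^2\;\Ga(x)\Ga(-x)\Ga(x).
\]
By Lemma~\ref{lem:fourier}\,(ii), $\Ga(\pm te_1)=t^{-d}\Psi+O(t^{-d-1})$. Here $\Psi$ is, up to sign, the Hessian at $e_1$ of the fundamental solution of the Laplacian. It is thus a non-zero multiple of the invertible matrix $I-d\,e_1e_1^*$.

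Take $t:=\lfloor\delta^{-20}\rfloor$ and $x:=te_1$. The terms with $j\ge60d+4$ contribute $O(\delta^5t^{-3d})$ to $K(x)$. By Proposition~\ref{prop:terms}\,(i) with $\ve=1/40$, those with $4\le j<60d+4$ contribute $O(\delta^{9/2}t^{-3d})$. The constant in Theorem~\ref{thm:K}\,(ii) is uniform in $\delta\le1/2$. So
\[
\Phi(e_1)=t^{3d}K(te_1)+O(\delta^5)=-\delta^4\,\E[\sigma(0)^2]^2\,\Psi^3+O(\delta^{9/2}),
\]
which is non-zero for small $\delta$.
\end{proof}

\section{Technical estimates}\label{app:tech}

We write $\check\phi(x)$ for the kernel with symbol $\phi$. As before, $\zeta$ is a smooth cut-off function which equals $1$ on $\{|\xi|\le1\}$ and $0$ on $\{|\xi|\ge2\}$.

\begin{lemma}\label{lem:fourier}
Let $\rho\ge1$ and $|x|\ge\rho^2$.
\begin{enumerate}[(i)]
\item Let $\beta>-d$ and let $l\ge2(d+\beta)$ be an integer. If $|\partial^\alpha\phi(\xi)|\le|\xi|^\beta(|\xi|^{-1}+\rho)^{|\alpha|}$ for $|\alpha|\le l$, then $|\check\phi(x)|\le C|x|^{-d-\beta}$.
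\item Let $\phi$ be homogeneous at scale $\rho$, and let $\Psi$ be the restriction to $\R^d\setminus\{0\}$ of the inverse Fourier transform of $\phi_0$. Then $\Psi$ is homogeneous of degree $-d$, its $C^1$-norm near the unit sphere is at most $C$, and $|\check\phi(x)-\Psi(x)|\le C\rho|x|^{-d-1}$. Here $C$ depends only on $d$ and on the $C_\alpha$ with $|\alpha|\le2d+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The part $\zeta(|x|\xi)\phi(\xi)$ has $L^1$-norm at most $C|x|^{-d-\beta}$. In the remaining part we integrate by parts $l$ times. This gives the bound
\[
C|x|^{-l}\int_{1/|x|\le|\xi|\le\pi}|\xi|^\beta(|\xi|^{-1}+\rho)^l\,d\xi\le C|x|^{-d-\beta}+C(\rho/|x|)^l ,
\]
and $(\rho/|x|)^l\le|x|^{-l/2}\le|x|^{-d-\beta}$.

(ii) Write $\phi_0=\zeta\phi_0+(1-\zeta)\phi_0$. The inverse Fourier transform of the first part is smooth. By integration by parts, that of the second part is $C^1$ away from the origin and is $O(|x|^{-d-1})$. This gives the statements on $\Psi$. It remains to apply (i) with $\beta=1$ to $\phi-\zeta\phi_0$.
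\end{proof}

For a bounded symbol $\phi$ of class $C^l$ away from the origin, put $s:=2d-\ve$ and
\[
\{\phi\}_l:=\max_{|\alpha|\le l}\ \sup_{0<|\xi|\le\pi}\frac{|\partial^\alpha\phi(\xi)|}{1+|\xi|^{s-|\alpha|}} .
\]

\begin{lemma}\label{lem:algebra}
\begin{enumerate}[(i)]
\item $\{\hat A\}_l\le C\,[A]_l$.
\item $[\check\phi]_k\le C\,\{\phi\}_l$ for $l=2(3d+k)$.
\item $\{\phi_1\phi_2\}_l\le C\{\phi_1\}_l\{\phi_2\}_l$ and $\{\phi^{-1}\}_l\le C(1+\sup|\phi^{-1}|)^{l+1}(1+\{\phi\}_l)^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Split $A=\sum_{i\ge0}A_i$ with a smooth dyadic partition of unity. For $|\alpha|\le l$, summation by parts gives
\[
|\partial^\alpha\hat A_i(\xi)|\le C\,[A]_l\,2^{i(|\alpha|-s)}\big(1\wedge(2^i|\xi|)^{-l}\big).
\]
Sum over $i$, using that $s$ is positive and not an integer.

(ii) Let $\{\phi\}_l=1$. The derivatives of order $2d$ are $O(|\xi|^{-\ve})$. Since $d\ge2$, we can integrate them along rays and along arcs of spheres. This shows that the derivatives of lower order have limits at the origin. Let $\phi_1$ be the corresponding Taylor polynomial of degree $2d-1$. The same integration gives $|\partial^\alpha(\phi-\zeta\phi_1)|\le C|\xi|^{s-|\alpha|}$ for $|\alpha|<2d$, and for $2d\le|\alpha|\le l$ this bound holds by assumption. The Fourier coefficients of $\zeta\phi_1$ decay faster than any power. For $k'\le k$, multiply $\phi-\zeta\phi_1$ by $k'$ components of $q$ and apply Lemma~\ref{lem:fourier}\,(i) with $\rho=1$ and $\beta=s+k'$.

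(iii) Both bounds follow from the Leibniz rule and the inequality
\[
(1+|\xi|^{s-i})(1+|\xi|^{s-i'})\le C(1+|\xi|^{s-i-i'}),\qquad|\xi|\le\pi .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACSY26} S.~Andres, X.~Chen, M.~Slowik and K.~Yin. Anchored Nash inequalities and heat kernel bounds for a class of random conductance models with long-range jumps. arXiv:2607.14718, 2026.

\bibitem{ADS16} S.~Andres, J.-D.~Deuschel and M.~Slowik. Heat kernel estimates for random walks with degenerate weights. \emph{Electron. J. Probab.} 21, 2016. arXiv:1412.4338.

\bibitem{ADS19} S.~Andres, J.-D.~Deuschel and M.~Slowik. Heat kernel estimates and intrinsic metric for random walks with general speed measure under degenerate conductances. \emph{Electron. Commun. Probab.} 24, 2019.

\bibitem{AH21} S.~Andres and N.~Halberstam. Lower Gaussian heat kernel bounds for the random conductance model in a degenerate ergodic environment. \emph{Stochastic Process. Appl.} 139, 2021.

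\bibitem{AN19} S.~Andres and S.~Neukamm. Berry--Esseen theorem and quantitative homogenization for the random conductance model with degenerate conductances. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 7, 2019.

\bibitem{AK24} S.~Armstrong and T.~Kuusi. Renormalization group and elliptic homogenization in high contrast. arXiv:2405.10732, 2024.

\bibitem{Bo18} J.~Bourgain. On a homogenization problem. \emph{J. Stat. Phys.} 172, 2018.

\bibitem{CN00} J.~G.~Conlon and A.~Naddaf. Green's functions for elliptic and parabolic equations with random coefficients. \emph{New York J. Math.} 6, 2000.

\bibitem{Da93} E.~B.~Davies. Large deviations for heat kernels on graphs. \emph{J. London Math. Soc. (2)} 47, 1993.

\bibitem{DD05} T.~Delmotte and J.-D.~Deuschel. On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model. \emph{Probab. Theory Related Fields} 133, 2005.

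\bibitem{Du23} M.~Duerinckx. Non-perturbative approach to the Bourgain--Spencer conjecture in stochastic homogenization. \emph{J. Math. Pures Appl.} 176, 2023.

\bibitem{DGL19} M.~Duerinckx, A.~Gloria and M.~Lemm. A remark on a surprising result by Bourgain in homogenization. \emph{Comm. Partial Differential Equations} 44, 2019.

\bibitem{DLP24} M.~Duerinckx, M.~Lemm and F.~Pagano. On Bourgain's approach to stochastic homogenization. Preprint, 2024.

\bibitem{GO11} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.

\bibitem{GQ26} A.~Gloria and S.~Qi. Moment bounds on correctors for the degenerate random conductance model. arXiv:2605.20115, 2026.

\bibitem{KL19} J.~Kim and M.~Lemm. On the averaged Green's function of an elliptic equation with random coefficients. \emph{Arch. Ration. Mech. Anal.} 234, 2019.

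\bibitem{Le02} F.~Lehner. Free cumulants and enumeration of connected partitions. \emph{European J. Combin.} 23, 2002.

\bibitem{MP14} A.~M{\aa}lqvist and D.~Peterseim. Localization of elliptic multiscale problems. \emph{Math. Comp.} 83, 2014.

\bibitem{MO15} D.~Marahrens and F.~Otto. Annealed estimates on the Green function. \emph{Probab. Theory Related Fields} 163, 2015.

\bibitem{NS98} A.~Naddaf and T.~Spencer. Estimates on the variance of some homogenization problems. Unpublished manuscript, 1998.

\bibitem{PMT16} D.~Paulin, L.~Mackey and J.~A.~Tropp. Efron--Stein inequalities for random matrices. \emph{Ann. Probab.} 44, 2016.

\bibitem{Wi71} K.-O.~Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} 5, 1971.

\end{thebibliography}

\end{document}
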